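\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\numberwithin{equation}{section}

\def\co{\colon\thinspace}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\tG}{\tilde{G}}

\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Reeb flows with a circle symmetry]{The $n+1$ conjecture for
Reeb flows with a circle symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}


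\begin{abstract}
Every Reeb flow on a closed manifold of dimension $2n+1$ is expected to
have at least $n+1$ periodic orbits. We prove this, on arbitrary closed
contact manifolds, for all contact forms that are invariant under a
non-trivial circle action. There is no assumption on non-degeneracy,
indices or fillability, and the action need not be free or transverse to
the contact structure. The bound is sharp; the best one known in this
generality was two. The proof has a local part, concerning periodic
orbits near a degenerate minimum of a Hamiltonian function, and a global
part, based on torus-equivariant Floer cohomology.
\end{abstract}

\maketitle

\section{Introduction}
Katok~\cite{kato73} found Finsler metrics with only finitely many closed
geodesics by composing a periodic geodesic flow with an irrational
rotation; see also~\cite{zill82}. Albers, Geiges and
Zehmisch~\cite{agz18} carried this idea over to Boothby--Wang bundles and
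obtained Reeb flows with arbitrarily large finite numbers of periodic
orbits. At the other end of the scale are the irrational ellipsoids of
dimension $2n+1$, which have $n+1$ periodic orbits. Section~3
of~\cite{agz18} records the conjecture that no closed contact manifold of
this dimension has fewer.

For $n=1$ this is a theorem of Cristofaro-Gardiner and
Hutchings~\cite{cghu16}. In higher dimensions, \c{C}ineli, Ginzburg and
G\"urel~\cite{cgg24} have proved it for dynamically convex forms on the
standard sphere. For non-degenerate forms much weaker index conditions
suffice, and the sphere may be replaced by other manifolds whose
equivariant symplectic homology is understood; see Abreu and
Macarini~\cite{abma26} and the references there.

On an arbitrary contact manifold no such homology is at hand, and much
less is known. Rukimbira~\cite{ruki95} established the conjecture for
$K$-contact forms, whose Reeb flow itself lies in a compact torus of
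symmetries; see also~\cite{gnt12}. If the contact form is merely
invariant under some circle action, the Reeb flow can be chaotic, and the
known lower bound is two. It is due to Banyaga and
Rukimbira~\cite{baru95}.

In this paper we prove the conjecture for all contact forms with a circle
symmetry. This class contains the examples of Katok and Ziller, the Reeb
flows of~\cite{agz18}, and all their invariant deformations, however
large. The bound $n+1$ even holds when orbits related by the symmetry
are counted only once. The precise statement is
Theorem~\ref{thm:main}. We do not settle the conjecture for forms without
symmetry.

Here is an outline. Let $\varphi^t$ be the Reeb flow of $\alpha$, let
$\psi^s$ be the circle action, with generator $X$, and let
$\mu=\alpha(X)$ be the moment map. If there are only finitely many
periodic orbits, they are all critical circles of~$\mu$. When $\mu$ has
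no zeros, the orbit space is a closed symplectic orbifold, and
Lusternik--Schnirelmann theory gives $n+1$ critical circles. In general
no argument of this kind can work: on $S^1\times S^{2n}$ there are moment
maps with only two critical circles.

Instead we study the equation $\varphi^T(p)=\psi^s(p)$. For rational $s$
its solutions are periodic, so they lie on the known orbits. At a
resonance of multiplicity $d$, a family of further solutions branches off
the maximum of~$\mu$. This family is confined to a single irrational
value of $s$, so it cannot escape to infinite period. We show in
Section~\ref{section:symmetry} that each such resonance forces at least
$d$ further periodic orbits. The multiplicities add up to $n$, provided
the maximum of $\mu$ is non-degenerate.

That it must be non-degenerate is the subject of
Section~\ref{section:minimum}. There we prove that near any degenerate
isolated minimum of a smooth Hamiltonian function the actions of the
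periodic orbits fill an interval (Theorem~\ref{thm:minimum}). Only the
statement of that theorem is needed in Section~\ref{section:symmetry}, so
the two sections can be read in either order.

\section{Periodic orbits near a degenerate minimum}
\label{section:minimum}
On $\C^n$ we use the form
$\lambda=\frac12\sum(x_j\,\rmd y_j-y_j\,\rmd x_j)$ and
$\omega=\rmd\lambda$. Hamiltonian vector fields are defined by
$\omega(X_H,\,.\,)=-\rmd H$.

Let $H$ be a smooth function on a neighbourhood of $0\in\C^n$ whose only
critical point is a minimum at the origin, with $H(0)=0$. Fix $h>0$. For
$\Lambda>0$, let $\cA_{\Lambda}\subset\R$ be the set of actions
\[ \int_x\lambda-T\bigl(H(x)+h\bigr) \]
of all non-constant orbits $x$ of $X_H$ of period $T\leq\Lambda$. The
period need not be minimal.

\begin{thm}
\label{thm:minimum}
If the Hessian of $H$ at the origin is degenerate, then $\cA_{\Lambda}$
contains an open interval for some~$\Lambda$.
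\end{thm}

\begin{rem}
For a positive definite quadratic form, $\cA_{\Lambda}$ is finite. If all
eigenvalues of the linearised vector field vanish, the origin is a
symplectically degenerate extremum, of the kind that occurs in the proofs
of the Conley conjecture by Hingston~\cite{hing09} and
Ginzburg~\cite{ginz10}. The difficulty here is the mixed case. The slow
orbits in the degenerate directions are very long, and we have no control
over their resonances with the fast elliptic directions. We detect them
by localisation with respect to an approximate symmetry. For
localisation arguments in the context of finitely many periodic orbits,
compare~\cite{shel22}.
\end{rem}

For the rest of this section we assume that the Hessian is degenerate and
that every $\cA_{\Lambda}$ has dense complement, and we derive a
contradiction.

\subsection{An approximate symmetry}
By \cite[Theorem~21.5.3]{horm85} there are linear symplectic coordinates
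$(z,w)\in\C^k\times\C^{n-k}$, with $0\leq k<n$, in which the quadratic
part of $H$ is
\begin{equation}
\label{eqn:quadratic}
\pi\sum_{j=1}^ka_j|z_j|^2+Q(w).
\end{equation}
Here $a_j>0$, and $Q$ is the sum of some (perhaps none) of the
$(\Real w_i)^2$. The following lemma is proved in
Appendix~\ref{appendix:normal}.

\begin{lem}
\label{lem:normal}
After a local symplectic change of coordinates tangent to the identity,
there are a unitary $S^1$-action on $\C^n$ with fixed point set $\{z=0\}$
and an invariant smooth function $H'$ such that $|H-H'|\leq CH^4$ near
the origin.
\end{lem}

Notice that the error is measured by $H$, not by the distance from the
origin. This matters because $H$ may be flat in the $w$-directions.

\subsection{A finite-dimensional model}
\label{subsection:model}
Fix a small closed ball $B\subset\{|x|^2<1/2\}$ about the origin, near
which $H/2\leq H'\leq 2H$, and on which $H$ vanishes only at~$0$. Choose
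smooth non-decreasing functions $\kappa,\chi$ on $[0,\infty)$ with
\begin{gather*}
\kappa(y)\leq y,\qquad \kappa(y)=y\;\text{ for }y\leq 3/2,\qquad
\kappa(y)=2\;\text{ for }y\geq 3,\\
y-1\leq\chi(y)\leq y,\qquad\chi(y)=0\;\text{ for }y\leq 1/2,\qquad
\chi(y)=y-1\;\text{ for }y\geq 2.
\end{gather*}
For small $E>0$ put
\[ K=E\bigl(\kappa(H/E)+\chi(|x|^2)\bigr),\qquad \Lambda=10/E,\]
where $\kappa(H/E)$ is extended by the constant $2$ outside~$B$. Define
$K'$ in the same way from~$H'$. Then $K'$ is $S^1$-invariant,
$\sup|K-K'|=O(E^4)$, and $K=H$ near $\{K\leq E\}$. A non-negative smooth
function satisfies $|\nabla H|^2\leq CH$ locally, so the Hessians of $K$
and $K'$ are bounded independently of~$E$.

For loops $x=\sum x_m\rme^{2\pi\rmi mt}$ of class $H^{1/2}$, with
$L^2$-norm $\|x\|$, and for $T\in[0,\Lambda]$, consider
\[ \Phi(T,x)=a(x)-T\int_0^1K(x)\,\rmd t,\qquad
a(x)=\int_x\lambda=\pi\sum m|x_m|^2.\]
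We apply the saddle point reduction of Amann and Zehnder~\cite{amze80}.
Let $P$ be the space of loops with modes $|m|\leq N$, and $V^{\pm}$ the
space of loops with modes $\pm m>N$. If $N\geq C_0/E$ for a suitable
constant $C_0$, then $\Phi$ is uniformly convex along $V^+$ and uniformly
concave along~$V^-$. For $\xi\in P$ the value
\[ S(T,\xi)=\min_{y^+\in V^+}\max_{y^-\in V^-}\Phi(T,\xi+y^++y^-)\]
is then attained at a unique saddle point $x$, and $S$ is smooth. We have
$\partial_TS=-\int K(x)\,\rmd t$, and $\rmd_{\xi}S=0$ if and only if $x$
is a $1$-periodic orbit of~$TK$. Unless stated otherwise we take
$N=\lceil C_0/E\rceil$.

We shall play off two functions against each other:
\[ F=S+ET,\qquad G=S-hT.\]
Since $K\geq 0$ and $K\geq E(|x|^2-1)$, they satisfy
\begin{equation}
\label{eqn:dT}
\partial_TG\leq-h,\qquad\partial_TF\leq-E\bigl(\|\xi\|^2-2\bigr).
\end{equation}
Put $Y=(0,\Lambda)\times P$ and
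\[ \sH(F;A_1,A_2)=H^*_c\bigl(Y\cap\{A_1<F\leq A_2\};\Q\bigr).\]
This is the \v{C}ech cohomology of the pair of one-point
compactifications of two closed sublevel sets. It is contravariant for
inclusions of such pairs.

\subsection{Levels without cohomology}
Let $\Sigma=\bigcup_{j=1}^k a_j^{-1}\Z$ be the set of periods of the
linearised flow. We call a tangent vector to
$\overline{Y}=[0,\Lambda]\times P$ \emph{admissible} if it equals
$\partial_T$ when $\|\xi\|^2\geq 3$, and has positive
$\partial_T$-component when $T\in\{0,\Lambda\}$. We call $A$ a
\emph{regular} value if at each point of $\overline{Y}\cap\{F=A\}$ some
admissible vector decreases~$F$. By Sard's theorem, applied to $F$ and to
its restriction to the boundary, and by~\eqref{eqn:dT}, the regular
values form an open and dense set.

\begin{lem}
\label{lem:invisible}
If $0<A_1<A_2<10$ are regular values and $[A_1,A_2]$ is disjoint from
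$E\Sigma$, then $\sH(F;A_1,A_2)=0$.
\end{lem}

\begin{proof}
By the exact sequence of a triple it suffices to treat
$A_1,A_2$ in a small interval $(A_0-\varepsilon,A_0+\varepsilon)$ about a
given $A_0\in(0,10)\setminus E\Sigma$.

\emph{Step 1.} Consider the compact set
\[ \cP=\{\rmd_{\xi}S=0,\ \partial_TF\geq 0\}\subset\overline{Y}.\]
Its points with $T>0$ are the $T$-periodic orbits of $H$ in $B$ of energy
at most $E$, and $G$ is their action. At every point outside $\cP$ some
admissible vector decreases both $F$ and~$G$.

The constant orbit gives a line $\{\xi=0\}$ in $\cP$, which meets
$\{F=A_0\}$ at $T_*=A_0/E\notin\Sigma$. Near $(T_*,0)$ there are no other
points of~$\cP$. Indeed, suppose non-constant orbits $x_i$ converged to
$0$, with periods tending to~$T_*$. Then a subsequence of
$\dot{x}_i/\max|\dot{x}_i|$ would converge to a non-zero $T_*$-periodic
solution of the linearised equation with mean value zero. But all
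$T_*$-periodic solutions of that equation are constant.

Choose a small open ball $U$ about $(T_*,0)$ whose closure meets $\cP$
only in $\{\xi=0\}$, and a function $b\geq 0$ supported in $U$ with
$b(T_*,0)>h/E$. Set
\[ \tG=G+b\cdot(F-A_0).\]
On $\{F=A_0\}$ we have $\rmd\tG=\rmd G+b\,\rmd F$. Hence at each point
of $\overline{U}\cap\{F=A_0\}$ some vector decreases both $F$ and $\tG$;
at $(T_*,0)$ we take~$-\partial_T$. For small $\varepsilon$ this remains
true on $\overline{U}\cap\{|F-A_0|\leq\varepsilon\}$, and the compact set
\[ \cP_*=\bigl(\cP\cap\{|F-A_0|\leq\varepsilon\}\bigr)\setminus U\]
consists of non-constant orbits. So on $\{|F-A_0|\leq\varepsilon\}$ the
situation is as follows:
\begin{itemize}
\item[(i)] at every point some admissible vector decreases~$\tG$;
\item[(ii)] outside $\cP_*$ some admissible vector decreases both $F$
and~$\tG$;
\item[(iii)] on $\cP_*$ we have $\tG=G\in\cA_{\Lambda}$.
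\end{itemize}

\emph{Step 2.} For $\sigma<\sigma'$ not in $\cA_{\Lambda}$, and $A<A'$
within $\varepsilon$ of $A_0$, consider the box
\[ \{A<F\leq A',\ \sigma<\tG\leq\sigma',\ 0\leq T<\Lambda\}.\]
We claim that its compactly supported cohomology vanishes in either of
the following cases:
\begin{itemize}
\item[(a)] $[A,A']$ consists of regular values;
\item[(b)] $\cP_*\cap\{\sigma\leq\tG\leq\sigma'\}$ does not meet the
levels $F=A$ and $F=A'$.
\end{itemize}
A partition of unity gives an admissible vector field on the closed box
which, in case~(a), decreases $F$ everywhere and $\tG$ on the faces
$\tG=\sigma,\sigma'$. In case~(b) it gives one which decreases $\tG$
everywhere and $F$ on the faces $F=A,A'$. In both cases the flow enters
through the three faces that belong to the box, and it leaves
transversely through the other three. By~\eqref{eqn:dT} every point
leaves in bounded time. So the union of the three missing faces is a
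proper deformation retract of the closed box, and the claim follows.

\emph{Step 3.} Choose disjoint intervals $J_1\ni A_1$ and $J_2\ni A_2$ of
regular values, open and within $\varepsilon$ of~$A_0$. For any
$\sigma\in\R$ the set $\{G=\sigma\}$ is a smooth hypersurface, and its
points in $\cP$ are critical points of the restriction of~$F$. By Sard's
theorem there are $A_i'\in J_i$ such that $\cP_*\cap\{G=\sigma\}$ misses
the levels $F=A_i'$. By compactness, the same $A_i'$ serve for all
values in a neighbourhood of~$\sigma$.

The function $\tG$ is bounded on $\{A_1\leq F\leq A_2\}$, and
$\cA_{\Lambda}$ has dense complement. We can therefore cut this region
into finitely many slabs $\{\sigma<\tG\leq\sigma'\}$, with
$\sigma,\sigma'\notin\cA_{\Lambda}$, for each of which some pair
$A_1',A_2'$ satisfies~(b). By~(a) we may replace $A_i'$ by $A_i$ without
changing the cohomology. The exact sequences for the slabs now show that
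$\{A_1<F\leq A_2,\ 0\leq T<\Lambda\}$ has no compactly supported
cohomology. Neither has its closed subset $\{T=0\}$, for there $F$ is the
quadratic form $a$, so this subset is a product with a half-open
interval. The lemma follows.
\end{proof}

\subsection{Localisation}
Let $F'$ be defined like $F$, but with $K'$ in place of~$K$. It is
$S^1$-invariant. Its restriction $F^0$ to the fixed point set
$Y^0=(0,\Lambda)\times P^0$ is the function which the construction of
Section~\ref{subsection:model} associates with the Hamiltonian
$K^0=K'|_{\{z=0\}}$ on~$\C^{n-k}$.

\begin{lem}
\label{lem:localisation}
There is a positive number $\eta=O(E^2)$ such that the map
\[ \sH(F^0;A_1+\eta,A_2+\eta)\longrightarrow\sH(F^0;A_1,A_2)\]
vanishes whenever $[A_1,A_2+\eta]\subset(0,10)\setminus E\Sigma$.
\end{lem}

\begin{proof}
We have $|F-F'|\leq\Lambda\sup|K-K'|\leq\delta$ for some positive
$\delta=O(E^3)$. The map
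\[ \sH(F';A_1+4\delta,A_2+4\delta)\longrightarrow\sH(F';A_1,A_2)\]
factors through $\sH(F;B_1,B_2)$ for regular values $B_1<B_2$ with
$B_i\in[A_i+\delta,A_i+3\delta]$. So it vanishes by
Lemma~\ref{lem:invisible}.

Let $D=\dim Y=O(1/E)$ and $\eta=4\delta(D+1)$. The shift by $\eta$ is a
composition of $D+1$ such maps. Each is zero on the $E_2$-page of the
spectral sequence of the Borel construction, and hence raises the
filtration. There are only $D+1$ rows, so the composition is zero on
$S^1$-equivariant cohomology. By the Borel localisation theorem
\cite[Chapter~III]{hsia75}, inverting the generator $t\in H^2(BS^1)$
turns equivariant cohomology naturally into the cohomology of the fixed
point set tensored with $\Q[t,t^{-1}]$. This gives the assertion.
\end{proof}

\subsection{A minimax value on the fixed point set}
We now use a linking argument in the manner of Hofer and
Zehnder~\cite[Chapter~3]{hoze94}. In this section all loops lie in
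$\C^{n-k}$, and $\Phi$, $S$, $V^{\pm}$ refer to~$K^0$. Split
$P^0=P_+\oplus P_-$ into the modes $m>0$ and $m\leq 0$, and write
$Z_A=\{F^0\leq A\}\subset Y^0$.

Suppose that $L$ is a linear symplectic map with
$TK^0(Lw)\leq\frac{\pi}{2}|w|^2$ for all~$w$. We claim that
\begin{equation}
\label{eqn:lower}
F^0(T,L\xi)\geq ET+\frac{\pi}{2}\|\xi\|^2\qquad\text{for }\xi\in P_+.
\end{equation}
Indeed, $L$ preserves $P^0$, $V^+\oplus V^-$ and $a$, and $LV^+$ is a
graph over~$V^+$. So $L(\xi+V^+)$ meets the translate of $V^-$ through
the saddle point for~$L\xi$. On the former space
$\Phi\geq\frac{\pi}{2}\|\xi\|^2$, and on the latter $\Phi\leq S(T,L\xi)$.

For small $T$ we may take $L$ to be the identity. Then
$\Gamma=\{T\}\times P_+$ meets each $Z_A$ in a compact set, so its Thom
class defines a class $\beta_A\in H^*_c(Z_A)$. These classes are
compatible with restriction. They do not change under isotopies of
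$\Gamma$ during which $\Gamma\cap Z_A$ stays in a compact set. Put
\[ c(E)=\inf\{A\co\beta_A\neq 0\}.\]

\begin{lem}
\label{lem:minimax}
The function $c$ is continuous and bounded above by $2\pi$, and
$c(E)/E\rightarrow\infty$ as $E\rightarrow 0$.
\end{lem}

\begin{proof}
Let $\xi_1(t)=\sqrt{2}\,\rme^{2\pi\rmi t}w_0$ with $|w_0|=1$. On
$\xi_1+P_-+V^-$ we have $a\leq 2\pi$ and $\int K^0\geq E$. Hence
$Z_{2\pi}$ contains the closed submanifold $(0,\Lambda)\times(\xi_1+P_-)$
of~$Y^0$. This meets $\Gamma$ transversely in one point, so
$\beta_{2\pi}\neq 0$.

Given $\varepsilon>0$, choose $L$ with $Q(Lw)\leq\varepsilon|w|^2$. Then
$K^0(Lw)\leq 2\varepsilon|w|^2$ for all $w$ once $E$ is small. Keeping
$T$ small, move $\Gamma$ to $\{T\}\times LP_+$ along a path of linear
symplectic maps. Then increase $T$ to $\pi/4\varepsilon$, which is less
than $\Lambda$ for small~$E$. By~\eqref{eqn:lower} this isotopy is
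permitted, and the final submanifold misses $Z_A$ for
$A<\pi E/4\varepsilon$. Thus $c(E)/E\geq\pi/4\varepsilon$ for small~$E$.

Next we check that $c(E)$ does not depend on $N\geq C_0/E$. Increasing
$N$ adds variables $y^+$ and $y^-$, in which the new function is
uniformly convex and concave, respectively, with the old function as
saddle value. Minimising over $y^+$ does not change $H_c^*$ of the
sublevel set, since the projection is proper with convex fibres. After
that, the $y^-$-fibre of the sublevel set is the whole space over points
of~$Z_A$. Over any other point it is the complement of a non-empty,
bounded, open convex set, which has $H_c^*=0$. So restriction to the
preimage of $Z_A$ is an isomorphism. It takes the new class to the
product of $\beta_A$ with the generator for the $y^-$-space.

We may therefore keep $N$ locally constant in~$E$. With $\tau=ET\in(0,10)$
as variable, $F^0$ is the reduction of $a-\tau\int(K^0/E-1)\,\rmd t$, and
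$K^0/E$ varies continuously with $E$ in the supremum norm. So $c$ is
continuous.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:minimum}}
Let $E$ be small and $c=c(E)$, so that $[c-2\eta,c+2\eta]\subset(0,10)$.
Since $\beta_{c-\eta}=0$, the class $\beta_{c+2\eta}$ lifts to
$\sH(F^0;c-\eta,c+2\eta)$. Since $\beta_{c+\eta}\neq 0$, the image of
this lift in $\sH(F^0;c-2\eta,c+\eta)$ is non-zero. By
Lemma~\ref{lem:localisation},
\[ \operatorname{dist}\bigl(c(E)/E,\Sigma\bigr)\leq 2\eta/E=O(E).\]
But $\Sigma$ is a finite (possibly empty) union of arithmetic
progressions, so it has gaps of a fixed length arbitrarily far out. By
Lemma~\ref{lem:minimax}, the function $c(E)/E$ passes through midpoints
of such gaps for arbitrarily small~$E$. This contradiction proves
Theorem~\ref{thm:minimum}.

\section{Reeb flows with a circle symmetry}
\label{section:symmetry}
Let $\alpha$ be a smooth contact form on a closed, connected manifold $M$
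of dimension $2n+1\geq 3$, with Reeb vector field $R$ and Reeb
flow~$\varphi^t$. Let $\psi^s$, $s\in\R/\Z$, be a non-trivial circle
action that preserves~$\alpha$. It commutes with~$\varphi^t$. Its
generator $X$ and moment map $\mu=\alpha(X)$ satisfy
$\iota_X\rmd\alpha=-\rmd\mu$, so the critical points of $\mu$ are the
points where $X=\mu R$. In particular, $\mu$ does not vanish identically.
Reversing the action if necessary, we may assume that
\[ \mu_0:=\max\mu>0.\]
Periodic orbits are counted geometrically, without their iterates.

\begin{thm}
\label{thm:main}
(a) The Reeb flow of $\alpha$ has at least $n+1$ periodic orbits, no two
of which are related by the circle action.

(b) Suppose that there are only finitely many periodic orbits up to the
circle action, and let $\gamma_0$ be a Reeb orbit on which $\mu=\mu_0$.
Then $\gamma_0$ is periodic, and it is a non-degenerate critical circle
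of~$\mu$. Let $\pm 2\pi\rmi a_1,\ldots,\pm2\pi\rmi a_n$, $a_j>0$, be the
transverse eigenvalues of the vector field $R-X/\mu_0$ along~$\gamma_0$.
Then there are distinct invariant periodic orbits
$\gamma_1,\ldots,\gamma_n$, with minimal periods $\tau_j$ and moments
$\mu_j=\mu(\gamma_j)<\mu_0$, such that $a_j$ is a rational multiple of
$(1-\mu_j/\mu_0)/\tau_j$.
\end{thm}

\begin{rem}
(1) Irrational ellipsoids show that (a) is sharp. For these one has
$a_j=(1-\mu_j/\mu_0)/\tau_j$.

(2) The form $p\,\rmd\theta+\lambda$ on
$\{p^2+|z|^2=1\}\subset T^*S^1\times\C^n$ is a contact form invariant
under rotation in~$\theta$. Its moment map $p$ has two critical circles.
So the $n+1$ invariant orbits in (b) are a consequence of the dynamical
assumption, not of the topology of the action.
\end{rem}

Part (a) follows from part (b), so from now on we make the assumption
of~(b).

\subsection{Relative periodic orbits}
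An invariant periodic orbit consists of critical points of~$\mu$.
Conversely, a critical point with $\mu\neq 0$ lies on an invariant
periodic orbit. We list all invariant periodic orbits as
$\gamma_0,\gamma_1,\ldots$, with minimal periods $\tau_j$ and
moments~$\mu_j$. This list is finite.

Any other periodic orbit sweeps out a $2$-torus. The group $\R^2$ acts on
this torus by $(T,s)\mapsto\varphi^T\psi^{-s}$, with a lattice as
stabiliser, and there are finitely many such tori. Given $\Lambda>0$,
call $s$ \emph{$\Lambda$-free} if it is rational and none of these
lattices contains a point $(T,s)$ with $0<T\leq\Lambda$. The
$\Lambda$-free numbers are dense in~$\R$. If $\varphi^T(p)=\psi^s(p)$
with $T>0$ and $s$ rational, then $p$ is periodic. This proves the
following lemma.

\begin{lem}
\label{lem:free}
If $s$ is $\Lambda$-free, $0<T\leq\Lambda$ and
$\varphi^T(p)=\psi^s(p)$, then $p$ lies on one of the~$\gamma_j$.
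\qed
\end{lem}

\subsection{The maximum of the moment map}
\label{subsection:maximum}
Let $D$ be a small $2n$-disc transverse to $\gamma_0$ at its centre. The
circle action defines a local diffeomorphism $\R/\Z\times D\rightarrow M$
under which $\partial_{\theta}$ corresponds to~$X$. The form $\alpha/\mu$
pulls back to the sum of $\rmd\theta$ and a primitive of a symplectic
form on~$D$. After choosing Darboux coordinates and adding a function on
$D$ to $\theta$, we have
\[ \alpha=\frac{\rmd\theta+\lambda}{h+H},\qquad h=\frac{1}{\mu_0},\qquad
H=\frac{1}{\mu}-\frac{1}{\mu_0}.\]
The only critical point of $H$ on $D$ is its minimum at the origin, and
\[ R=X_H+\bigl(h+H-\lambda(X_H)\bigr)\partial_{\theta}.\]
Thus a $T$-periodic orbit $x$ of $X_H$ gives a solution of
$\varphi^T(p)=\psi^s(p)$ with
\[ s=T\bigl(H(x)+h\bigr)-\int_x\lambda.\]
By Lemma~\ref{lem:free}, the set $-\cA_{\Lambda}$ contains no
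$\Lambda$-free number. Theorem~\ref{thm:minimum} now shows that the
Hessian of $H$ is positive definite. So $\gamma_0$ is a non-degenerate
critical circle, and we may assume that
\[ H=\pi\sum_{j=1}^na_j|z_j|^2+O(|z|^3).\]

\subsection{A family of Hamiltonian functions}
Divide $a_1,\ldots,a_n$ into commensurability classes. Fix one class, and
let $d$ be the number of its members, counted with multiplicity. Choose
$T_0>0$ such that $T_0a_j$ is an integer precisely for the members of
this class, and put $s_0=T_0/\mu_0$. Let
\[ J=\{j\co T_0-s_0\mu_j\in\tau_j\Z\}.\]
Notice that $0\in J$. Our aim is the following statement.

\begin{prop}
\label{prop:resonance}
The numbers $\mu_j$, $j\in J$, take at least $d$ distinct values other
than~$\mu_0$.
\end{prop}

This may be regarded as a global counterpart of the bifurcation theorem
of Fadell and Rabinowitz~\cite{fara78}. The idea of following a
bifurcating family until it meets another trivial solution is familiar
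from~\cite{alyo78}.

On the symplectisation $W=\R^+\times M$, with symplectic form
$\rmd(\rho\alpha)$, the functions $\rho$ and $\rho\mu$ generate $R$
and~$X$. For small $\delta$ consider
\[ K_{\delta}=\frac{\rho^2}{2}-s_0\rho\mu+\delta\rho(\mu_0-\mu).\]
This family is non-decreasing in $\delta$, and its Hamiltonian vector
field is
\[ (\rho+\delta\mu_0)R-(s_0+\delta)X.\]
So the $1$-periodic orbits of $K_{\delta}$ are the solutions of
$\varphi^T(p)=\psi^s(p)$ with $T=\rho+\delta\mu_0$ and $s=s_0+\delta$.
The action $\int_x\rho\alpha-\int K_{\delta}(x)\,\rmd t$ of such an orbit
is $\rho^2/2$.

Put $A_0=T_0^2/2$ and $W_0=\{T_0/2\leq\rho\leq 2T_0\}$. The action
spectrum of $K_0$ in $W_0$ is closed and nowhere dense. Choose a short
interval $I$ about $A_0$ whose endpoints are not in this spectrum. For
small $\delta$ they are not in the spectrum of $K_{\delta}$ either.

Call $\delta\neq 0$ \emph{good} if it is small and $s_0+\delta$ is
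$3T_0$-free. There are good $\delta$ of either sign arbitrarily close
to~$0$. For good $\delta$, Lemma~\ref{lem:free} shows that every
$1$-periodic orbit in $W_0$ lies over some $\gamma_j$, with
$T-s\mu_j\in\tau_j\Z$. If $I$ is short enough, the orbits with action in
$I$ therefore form one circle $O_j$ for each $j\in J$. This circle lies
at the level
\begin{equation}
\label{eqn:level}
\rho=T_0-\delta(\mu_0-\mu_j),
\end{equation}
and its loops follow $\gamma_j$ for Reeb time $T_0-s_0\mu_j$. The circle
$O_0$ consists of constant loops and does not depend on~$\delta$. It has
the \emph{highest} action in $I$ for $\delta>0$, and the \emph{lowest}
for $\delta<0$.

\subsection{Equivariant Floer cohomology in a short action window}
The torus $\TT^2$ acts on loops in $W$ by
$\bigl((s,t)\cdot x\bigr)(t')=\psi^sx(t'+t)$, and the action functional
of $K_{\delta}$ is invariant. We use $\TT^2$-equivariant Floer cohomology
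with real coefficients, defined by the Borel construction; see
\cite{booa17,gigu20} for loop rotation and \cite{lieb21} for its
combination with an action on the target. This is a $\Z_2$-graded module
over
\[ \cR=\R[[u,v]],\]
the completed cohomology ring of $B\TT^2$. The generator $u$ belongs to
$\psi$, and $v$ to loop rotation.

No filling of $M$ is needed, because we only work in the window $I$ and
only count trajectories contained in~$W_0$. This is Floer's
construction~\cite{floe89} for isolated invariant sets. To verify the
isolation, suppose that for shorter and shorter $I$, and with $\delta$
and the perturbations tending to zero, there were Floer or continuation
trajectories in $W_0$ touching~$\partial W_0$. Their energies tend to
zero, and there is no bubbling because $W$ is exact. After translation, a
subsequence converges to a $1$-periodic orbit of $K_0$ of action $A_0$
that meets~$\partial W_0$. But all orbits of that action lie in
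$\{\rho=T_0\}$.

Thus, for $I$ short and then $\delta$ small, the groups
$\HF_{I'}(K_{\delta})$ are defined for all intervals $I'\subset I$ with
non-critical endpoints. They have the following standard properties.
\begin{itemize}
\item[(F1)] For $A<A'<A''$ there is an exact triangle of $\cR$-modules
\[ \HF_{(A',A'')}\longrightarrow\HF_{(A,A'')}\longrightarrow
\HF_{(A,A')}\longrightarrow\HF_{(A',A'')}.\]
\item[(F2)] For $\delta_-<\delta_+$ there are $\cR$-linear continuation
maps $\HF_{I'}(K_{\delta_+})\rightarrow\HF_{I'}(K_{\delta_-})$,
compatible with (F1). For $I'=I$ this map is an isomorphism, since the
endpoints of $I$ never become critical.
\item[(F3)] If $\delta$ is good and $I'$ contains a single critical
value, then $\HF_{I'}(K_{\delta})$ is the direct sum of the local groups
$\HF(K_{\delta};O_j)$ of the circles at that level.
\end{itemize}

\subsection{The local groups}
An element $(s,t)\in\TT^2$ moves the loops in $O_j$ by Reeb time
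$s\mu_j+t(T_0-s_0\mu_j)$. So $\TT^2$ acts on $O_j$ through a character
whose Euler class is a non-zero multiple of
\[ \ell_j=\mu_ju+(T_0-s_0\mu_j)v.\]
We have $\ell_0=\mu_0u$. The forms $\ell_i$ and $\ell_j$ are proportional
only if $\mu_i=\mu_j$.

The circles $O_j$ with $j\neq 0$ may be arbitrarily degenerate. The next
lemma is all that we need to know about them.

\begin{lem}
\label{lem:local}
For good $\delta$, the group $\HF(K_{\delta};O_j)$ is a free module over
$\cR/(\ell_j)$.
\end{lem}

\begin{proof}
Let the circle $S\subset\TT^2$ be the identity component of the
stabiliser of a loop $x\in O_j$, and let $p\in M$ be the projection
of~$x(0)$. We first show that $S$ acts trivially on the kernel of the
Hessian at~$x$, that is, on the fixed vectors of the linearised time-one
map.

The maps $\varphi^{\mu_j\tau}\psi^{-\tau}$ fix $p$ and act on
$\ker\alpha_p$ as a one-parameter group~$\rme^{\tau B}$. On $O_j$ we have
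$(T,s)=(T_0+\delta\mu_j,s_0+\delta)$. So the linearised time-one map
acts on $\ker\alpha_p$ as $L\rme^{\delta B}$, where $L$ is independent of
$\delta$ and commutes with~$B$. For small $\delta\neq 0$ the fixed
vectors of $L\rme^{\delta B}$ lie in the generalised kernel of~$B$. The
group $S$ acts on them through the maps $\rme^{\tau B}$, hence
unipotently, and hence trivially because $S$ is compact. On the plane
spanned by $\partial_{\rho}$ and $R$, the time-one map is a shear that
fixes only the direction tangent to~$O_j$.

Write $\TT^2=S\times S'$. We compute the local group with $S$-invariant
almost complex structures and perturbations, parametrised by the Borel
space of $S'$ only. The local trajectories stay $C^1$-close to $O_j$, and
we have just seen that the Hessian is invertible normal to the $S$-fixed
loops. So the linearised Floer operator is invertible in the normal
directions. By the implicit function theorem, all local orbits and
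trajectories consist of $S$-fixed loops, and they are regular as soon as
they are regular within the fixed loops.

If $\mu_j\neq 0$, the fixed loops are those of the form
$t\mapsto\psi^{ct}(q)$, with $c=T_0/\mu_j-s_0$ and $\psi^c(q)=q$. They
form a finite-dimensional manifold, on which Floer's equation is a
gradient equation. If $\mu_j=0$, they are the loops in the fixed point
set of $\psi$, which is a symplectic submanifold of~$W$. In either case
invariant perturbations suffice for transversality within the fixed
loops.

Since $S$ acts trivially on all the moduli spaces, the
$\TT^2$-equivariant local group is the (completed) tensor product of the
$S'$-equivariant one with $H^*(BS)$. The class $\ell_j$ spans
$H^2(B(\TT^2/S))$, so it acts on the first factor as a multiple of the
shift operator. In characteristic zero the shift operator vanishes on the
local Morse or Floer cohomology of an isolated critical circle with
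finite stabiliser, see~\cite[Section~2]{gigu20}. This proves the lemma.
\end{proof}

The local group of $O_0$ is $\Z$-graded, since $O_0$ consists of constant
loops.

\begin{lem}
\label{lem:jump}
There is an integer $i$ such that for good $\delta$ the group
$\HF(K_{\delta};O_0)$ is isomorphic to $\cR/(u)=\R[[v]]$, with generator
in degree $i$ if $\delta<0$, and in degree $i+2d$ if $\delta>0$.
\end{lem}

\begin{proof}
In the model of Section~\ref{subsection:maximum} put $r=\rho\mu$ and
$\zeta=\sqrt{r}\,z$. Then $\rho\alpha=r\,\rmd\theta+\lambda$ in the
coordinates $(r,\theta,\zeta)$, and
\[ K_{\delta}=\tfrac12r^2(h+H)^2-s_0r+\delta\mu_0rH.\]
The circle $O_0$ is given by $r=T_0\mu_0$, $\zeta=0$. The quadratic part
of $K_{\delta}$ along it is
\[ \tfrac12h^2(r-T_0\mu_0)^2+(T_0+\delta\mu_0)\,\pi\sum a_j|\zeta_j|^2.\]
So $O_0$ is Morse--Bott non-degenerate for small $\delta\neq 0$. As
$\delta$ increases through zero, exactly $d$ of the rotation numbers
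$(T_0+\delta\mu_0)a_j$ increase through an integer, and the index rises
by~$2d$. The finite isotropy group of $\gamma_0$ acts unitarily on
$\zeta$, so the orientation system is trivial. The local group is
therefore $H^*_{\TT^2}(O_0)=\cR/(u)$, shifted by the index.
\end{proof}

\subsection{Crossing a resonance}
We now compare the two sides of the resonance.

\begin{proof}[Proof of Proposition~\ref{prop:resonance}]
Choose good numbers $\delta_-<0<\delta_+$, and write
$\mathsf{M}^{\pm}=\HF_I(K_{\delta_{\pm}})$. Let $\mathsf{A}^{\pm}$ be the
cohomology of a tiny window about $A_0$. By (F3) this is the sum of the
local groups with $\mu_j=\mu_0$. Let $\mathsf{C}^{\pm}$ be the cohomology
of the part of $I$ that contains all the other critical values.
By~\eqref{eqn:level} and (F1) we have exact sequences
\[ \mathsf{A}^+\longrightarrow\mathsf{M}^+\longrightarrow\mathsf{C}^+,
\qquad
\mathsf{M}^-\longrightarrow\mathsf{A}^-\longrightarrow\mathsf{C}^-.\]
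Let $m$ be the number of distinct values $\mu_j\neq\mu_0$, $j\in J$, and
let $\Pi\in\cR$ be the product of the $m$ corresponding forms~$\ell_j$.
By Lemma~\ref{lem:local}, each critical level is annihilated by its own
form. Hence $\Pi\cdot\mathsf{C}^+=0$ by (F1).

Next, on the cohomology of any window, every linear form that is not
proportional to the form of one of its critical levels acts injectively.
For a single level this is Lemma~\ref{lem:local}. In general, split off
the lowest level. The connecting map from that level to the rest of the
window vanishes, because its source is annihilated by a form which, by
induction, is injective on its target. So (F1) becomes a short exact
sequence, and the claim follows. In particular, $u$ is injective
on~$\mathsf{C}^-$. Since $u\cdot\mathsf{A}^-=0$, the map
$\mathsf{M}^-\rightarrow\mathsf{A}^-$ is surjective.

Let $e\in\mathsf{A}^-$ be the generator of $\HF(K_{\delta_-};O_0)$, of
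degree~$i$. Lift it to $\mathsf{M}^-$ and then, by (F2), to an element
$\tilde{e}\in\mathsf{M}^+$. The element $\Pi\tilde{e}$ maps to zero in
$\mathsf{C}^+$, so it comes from~$\mathsf{A}^+$. Therefore $\Pi e$ lies
in the image of
\[ \mathsf{A}^+\longrightarrow\mathsf{M}^+
\stackrel{\cong}{\longrightarrow}\mathsf{M}^-\longrightarrow
\mathsf{A}^-.\]
By (F2) this composition is the continuation map of the tiny window.
The homotopy $K_{\delta}$ is monotone, and the critical value at both
ends is~$A_0$. So the unperturbed continuation trajectories in this
window have zero energy, and after a small perturbation each of them
stays near a single circle~$O_j$. Thus the composition is the direct sum
of local continuation maps, and the one at $O_0$ preserves the
$\Z$-grading.

Modulo $u$, the polynomial $\Pi$ is a non-zero multiple of~$v^m$. So
$\Pi e$ is a non-zero element of degree $i+2m$ in the image of
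$\HF(K_{\delta_+};O_0)$. By Lemma~\ref{lem:jump}, that group vanishes in
degrees below $i+2d$. Hence $m\geq d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The non-degeneracy of $\gamma_0$ was established in
Section~\ref{subsection:maximum}. For a commensurability class with $d$
members, Proposition~\ref{prop:resonance} provides $d$ distinct invariant
periodic orbits $\gamma_j$ with $\mu_j<\mu_0$ and $j\in J$. The condition
$j\in J$ says that
\[ \frac{1-\mu_j/\mu_0}{\tau_j}\in\frac{1}{T_0}\Z.\]
The number on the left is non-zero and depends only on~$\gamma_j$, and
it is commensurable with the members of the class. Different classes
therefore give different orbits. The numbers $d$ add up to $n$, so after
renumbering we have orbits $\gamma_1,\ldots,\gamma_n$ as required in~(b).
Together with $\gamma_0$ they are $n+1$ distinct invariant periodic
orbits, which also proves~(a).

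\appendix

\section{A normal form calculation}
\label{appendix:normal}
We adapt the Birkhoff normal form procedure, replacing the maximal ideal
by the Jacobian ideal.

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
If $k=0$, take $H'=H$ and the trivial action. So let $k\geq 1$. In the
ring of smooth germs at the origin, let $I$ be the ideal generated by the
first derivatives of $H$, or equivalently by the components of~$X_H$. It
does not depend on the coordinates. Since $|\nabla H|^2\leq CH$, it
suffices to make $H$ invariant modulo~$I^8$.

Let $q=\pi\sum a_j|z_j|^2$, and let the torus $\TT$ be the closure of the
flow of~$q$. A circle in $\TT$ whose direction is close to that flow has
fixed point set $\{z=0\}$. So it is enough to achieve $\TT$-invariance.

\emph{Terms linear in $z$.} Let $A=DX_H$, and let $\Pi(x)$ be the
spectral projection of $A(x)$ for the $2k$ eigenvalues near the
$\pm2\pi\rmi a_j$. The section $Y=\Pi X_H$ of the bundle
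$\operatorname{im}\Pi$ is transverse to the zero section at the origin.
Its zero set is tangent to $\{z=0\}$, and hence symplectic. After a
symplectic change of coordinates tangent to the identity, this zero set
equals $\{z=0\}$. Then $z=C(x)Y$ for a smooth matrix $C$, so the
components of $z$ lie in~$I$. Along $\{z=0\}$ we have
$\Pi AX_H=AY=0$, and therefore
\[ \rmd z(X_H)=C\,DY(X_H)=C\,\bigl(D\Pi(X_H)\bigr)X_H.\]
Thus $\partial_zH(0,w)$ lies in the square of the restriction of $I$ to
$\{z=0\}$. Put $f(w)=H(0,w)$. By Nakayama's lemma, $I$ is generated by
the components of $z$ and~$\nabla f$. Taylor expansion in $z$ gives
\begin{equation}
\label{eqn:mod3}
H\equiv f(w)+q_w(z)\mod I^3,
\end{equation}
with quadratic forms $q_w$ such that $q_0=q$.

\emph{Terms quadratic in $z$.} The Poisson bracket with $q$ is invertible
on the non-trivial weight spaces of $\TT$ in the space of quadratic
forms. By the implicit function theorem there are Hamiltonian matrices
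$B(w)$, with $B(0)=0$, such that $q_w\circ\rme^{B(w)}$ is
$\TT$-invariant. Regard the quadratic Hamiltonian of $B(w)$ as a function
of $(z,w)$. Its time-one map has the form
\[ (z,w)\longmapsto\bigl(\rme^{B(w)}z+O(|z|^3),\,w+O(|z|^2)\bigr).\]
It preserves $I$ and changes $f$ by an element of~$I^3$. So we may assume
that $q_w$ in~\eqref{eqn:mod3} is $\TT$-invariant.

\emph{Higher terms.} Suppose that $H$ is invariant modulo $I^m$ for some
$m\geq 3$. Modulo $I^{m+1}$ the error has the form $p_w(z,\nabla f(w))$,
where $p_w(z,y)$ is a homogeneous polynomial of degree $m$ that depends
smoothly on~$w$. By~\eqref{eqn:mod3} we have
$X_H\equiv(X_{q_w}(z),\rmi\nabla f(w))$ modulo~$I^2$. Hence, for any
family $p'_w$ of such polynomials,
\[ X_H\bigl(p'_w(z,\nabla f)\bigr)\equiv(L_wp'_w)(z,\nabla f)
\mod I^{m+1},\]
where $L_w$ is differentiation along the linear vector field
$\bigl(X_{q_w}(z),D^2f(w)\,\rmi y\bigr)$.

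The operator $L_w$ commutes with~$\TT$. By~\eqref{eqn:quadratic}, the
map $y\mapsto D^2f(0)\,\rmi y$ is nilpotent. So $L_0$, and hence $L_w$
for small $w$, is invertible on the non-trivial weight spaces. We can
therefore solve $L_wp'_w=p_w-\overline{p}_w$, where $\overline{p}_w$ is
the average of $p_w$ over~$\TT$.

Let $\Psi$ be the time-one map of $g=p'_w(z,\nabla f)\in I^m$. The
vector field $X_g$ has components in $I^{m-1}$, so its flow preserves $I$
and is tangent to the identity at the origin. Taylor's formula gives
\[ H\circ\Psi\equiv H+X_g(H)=H-X_H(g)\mod I^{2m-2}.\]
Since $2m-2\geq m+1$, the function $H\circ\Psi$ is invariant
modulo~$I^{m+1}$. After five such steps we reach~$I^8$.
\end{proof}

\end{document}
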